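\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{propo}{Proposition}[section]
\newtheorem{corol}[propo]{Corollary}
\newtheorem{theor}[propo]{Theorem}
\newtheorem{lemma}[propo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[propo]{Definition}
\theoremstyle{remark}
\newtheorem{remar}[propo]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}

\title[Inscribed arrangements are inductively free]
{Inscribed arrangements and Coxeter ideals are inductively free}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mirrors of a finite Coxeter group which meet any given ball form an inductively free arrangement. More generally, if an arrangement has a zonotope inscribed in a sphere, then sorting its hyperplanes by their weighted distance from any generic point yields an inductive chain, and the same is true for all its restrictions. The proof rests on a Yang--Baxter equation and needs neither a classification nor a computer. With some further work we obtain that every ideal of every finite root system, crystallographic or not, is inductively free.
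\end{abstract}

\maketitle

\section{Introduction}

An arrangement of hyperplanes is inductively free if it can be built from the empty arrangement by repeated use of \textsc{Terao}'s Addition-Theorem. To prove this for a given arrangement one has to find a suitable ordering of its hyperplanes, then an ordering for each restriction which occurs along the way, and so on.

\textsc{Barakat} and \textsc{Cuntz} \cite{BC} showed that crystallographic arrangements are hereditarily inductively free and that \textsc{Coxeter} arrangements are inductively free; see \cite{HR} for the restrictions of $H_4$. They use the classification, and they find the orderings for the exceptional types by computer. The subarrangements given by ideals of crystallographic root systems are free by \cite{ST,ABCHT}. \textsc{Cuntz}, \textsc{R\"ohrle} and \textsc{Schauenburg} \cite{CRS} completed the proof that they are inductively free, again by computer, and asked for a conceptual argument.

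Here we show that good orderings come from Euclidean geometry. Give each hyperplane $H$ of a real arrangement $\Ac$ a \emph{width} $c_H>0$, and let $z_H$ be a normal vector of length $c_H$. We call $(\Ac,c)$ \emph{inscribed} if the vertices of the zonotope $\sum_H[-z_H,z_H]$ lie on a sphere. This class was studied by \textsc{Manecke} and \textsc{Sanyal} \cite{MS}. It contains the \textsc{Coxeter} arrangements with arbitrary invariant widths, and it is closed under restriction. Hence it contains all irreducible crystallographic arrangements of rank at least four, as these are restrictions of \textsc{Weyl} arrangements \cite{CL}.

Our main result (Thm.~\ref{main}) is that \emph{for every inscribed arrangement and every point $x$, the section
\[ \Ac(x)=\{H\in\Ac\mid \operatorname{dist}(x,H)<c_H\} \]
is inductively free, and for generic $x$ the ordering by $\operatorname{dist}(x,H)/c_H$ gives an inductive chain}. In particular, inscribed arrangements are hereditarily inductively free, and the mirrors of a finite \textsc{Coxeter} group which meet a ball form an inductively free arrangement. The proof uses no group, no lattice and no classification. It treats $H_4$ and $E_8$ alike, and it contains the theorem of \cite{CRS}.

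In type $H_4$ there are ideals which are not sections \cite{CK}. Nevertheless we deduce, now distinguishing cases, that \emph{every ideal of every finite root system, with arbitrary root lengths, is inductively free} (Thm.~\ref{ideals}). This removes the crystallographic hypothesis from the freeness theorems of \cite{ABCHT} and \cite{CRS}.

These results have two limits. Sections need not be hereditarily free, since this already fails for ideals of type $D$ \cite{AMR}. Further, we do not recover the theorem of \cite{BC} for those crystallographic arrangements of rank three which are not inscribed. In fact we show that for one of them the conclusion of Thm.~\ref{main} fails for all widths satisfying a natural condition on heights.

Section~\ref{prel} collects the facts on free arrangements which we need, and Section~\ref{insc} describes the sections of inscribed arrangements. The heart of the proof is Section~\ref{ybe}, where two counting identities are derived from a \textsc{Yang--Baxter} equation. We prove the main result in Section~\ref{indfree} and treat ideals in Section~\ref{ide}. The last section contains the counterexample.

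\section{Preliminaries on arrangements}\label{prel}

Our reference is \cite{OT}. An arrangement $\Bc$ is a finite set of linear hyperplanes in a Euclidean space $V$. We write $L(\Bc)$ for its intersection lattice and $D(\Bc)$ for its module of derivations. If this module is free, then $\Bc$ is \emph{free}, and $\exp\Bc$ denotes the multiset of degrees of a homogeneous basis. For any subspace $X\subseteq V$ let
\[ \Bc_X=\{H\in\Bc\mid X\subseteq H\},\qquad \Bc^X=\{H\cap X\mid H\in\Bc\setminus\Bc_X\}. \]

\begin{defin}[{\cite[Def.~4.53]{OT}}]
The \emph{inductively free} arrangements are defined recursively. Empty arrangements are inductively free. If $H\notin\Bc$, if $\Bc$ and $\Bc^H$ are inductively free, and if $\exp\Bc^H\subseteq\exp\Bc$, then $\Bc\cup\{H\}$ is inductively free. A sequence of such steps is an \emph{inductive chain}. We call $\Bc$ \emph{hereditarily inductively free} if $\Bc^X$ is inductively free for all $X\in L(\Bc)$.
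\end{defin}

Arrangements of rank at most two are inductively free, and so are products of inductively free arrangements \cite[Prop.~2.10]{HR}.

Let $b_2(\Bc)=\sum_Y(|\Bc_Y|-1)$, where $Y\in L(\Bc)$ runs through the flats of codimension two. For $H\notin\Bc$ we have
\begin{equation}\label{b2}
b_2(\Bc\cup\{H\})=b_2(\Bc)+|\Bc^H|,
\end{equation}
and we put
\[ \Delta(\Bc,H)=b_2(\Bc)-b_2(\Bc^H)-|\Bc^H|\,(|\Bc|-|\Bc^H|). \]

\begin{theor}[{\textsc{Terao}, \cite[Thms.~4.46, 4.51, 4.137]{OT}}]\label{terao}
Let $H\notin\Bc$, and suppose that $\Bc$ and $\Bc\cup\{H\}$ are free. Then $\Bc^H$ is free, and with $d=|\Bc|-|\Bc^H|$ we have
\[ \exp\Bc=\exp\Bc^H\cup\{d\},\qquad \exp(\Bc\cup\{H\})=\exp\Bc^H\cup\{d+1\}. \]
Moreover $\Delta(\Bc,H)=0$.
\end{theor}

The last assertion holds because $b_2$ of a free arrangement is the second elementary symmetric function of its exponents. We also need the following form of the division theorem; $\Delta$ is the number called $r_0$ in \cite{A}.

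\begin{theor}[{\textsc{Abe}, \cite[Thm.~1.1, Rem.~1.8]{A}}]\label{abe}
Let $H\notin\Bc$. If $\Bc^H$ is free and $\Delta(\Bc,H)=0$, then $\Bc\cup\{H\}$ is free.
\end{theor}

\begin{lemma}\label{local}
We have $\Delta(\Bc,H)=\sum_Y\Delta(\Bc_Y,H)$, where $Y\in L(\Bc^H)$ runs through the flats of codimension three in $V$.
\end{lemma}
\begin{proof}
Since $|\Bc|-|\Bc^H|=\sum_{X\in\Bc^H}(|\Bc_X|-1)$, we get
\[ \Delta(\Bc,H)=\sum_{X''}(|\Bc_{X''}|-1)-b_2(\Bc^H)-\sum_{(X,X')}(|\Bc_X|-1). \]
Here $X''\not\subseteq H$ runs through flats of $\Bc$ of codimension two, and $(X,X')$ through the ordered pairs of distinct elements of $\Bc^H$. Now group the terms according to $Y=X''\cap H$, resp.\ $Y=X\cap X'$.
\end{proof}

\begin{lemma}\label{jump}
Let $H\ne H'$ be hyperplanes and $X=H\cap H'$. Let $\Cc$ be an arrangement with $\Cc_X=\emptyset$, and let $\Ec\neq\emptyset$ be an arrangement of hyperplanes containing $X$ with $H,H'\notin\Ec$. Then
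\begin{align*}
\Delta(\Cc\cup\Ec\cup\{H'\},H)-\Delta(\Cc\cup\Ec,H)&=|\Cc^{H'}|-|\Cc^H|,\\
\Delta(\Cc\cup\{H'\},H)-\Delta(\Cc,H)&=|\Cc^H|+|\Cc^{H'}|-|\Cc|-|\Cc^X|.
\end{align*}
\end{lemma}
\begin{proof}
We use \eqref{b2}. In the first case the restriction to $H$ remains $\Cc^H\cup\{X\}$, and $b_2$ grows by $|\Cc^{H'}|+1$. In the second case the restriction gains the element $X$, and the three terms in the definition of $\Delta$ grow by $|\Cc^{H'}|$, $|\Cc^X|$ and $|\Cc|-|\Cc^H|$.
\end{proof}

\section{Inscribed arrangements}\label{insc}

Let $\Ac$ be an arrangement with widths $c_H>0$. Each of the two normal vectors $z$ of $H$ of length $c_H$ defines a linear form $\alpha=\langle z,\cdot\rangle/\langle z,z\rangle$, which we call a \emph{root}. We write
\[ z_\alpha=z,\qquad H_\alpha=H,\qquad \hat H_\alpha=\{x\in V\mid\alpha(x)=1\}. \]
The \emph{section} at $x\in V$ is then
\[ \Ac(x)=\{H_\alpha\mid\ |\alpha(x)|<1\}. \]
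For a chamber $K$, let $R^K_+$ be the set of roots which are positive on $K$. Such a root is \emph{simple} for $K$ if its kernel is a wall of $K$. The vertices of the zonotope $Z=\sum_H[-z_H,z_H]$ are the points
\[ v_K=\sum_{\alpha\in R^K_+}z_\alpha. \]

\begin{defin}
The pair $(\Ac,c)$ is \emph{inscribed} if all $v_K$ have the same length.
\end{defin}

Arrangements which admit such widths are called strongly inscribable in \cite{MS}. A finite reflection group permutes its chambers transitively, so its arrangement is inscribed for all invariant widths. The next two lemmas are essentially contained in \cite{MS}. We include the proofs because we need the formulas.

\begin{lemma}\label{height}
If $(\Ac,c)$ is inscribed, then for all chambers $K$ and all $\alpha\in R_+^K$,
\begin{equation}\tag{H}\label{H}
\alpha(v_K)=1\ \text{ if $\alpha$ is simple for $K$},\qquad \alpha(v_K)>1\ \text{ otherwise}.
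\end{equation}
\end{lemma}
\begin{proof}
The point $v_K-2z_\alpha$ lies in $Z$. A vertex of $Z$ is a sum of points of the segments in only one way, so this point is a vertex if and only if $\alpha$ is simple. All points of $Z$ other than the vertices lie strictly inside the sphere. The claim now follows from
\[ |v_K|^2-|v_K-2z_\alpha|^2=4|z_\alpha|^2(\alpha(v_K)-1).\qedhere \]
\end{proof}

A localization $\Ac_X$ keeps its widths, and we often view it as an arrangement in $X^\perp$. For $H=H_\alpha$, let $\pi$ be the orthogonal projection onto $H$. We give $Y\in\Ac^H$ the width
\[ c_Y=\sum_{H'\in\Ac_Y\setminus\{H\}}|\pi z_{H'}|. \]

\begin{lemma}\label{closed}
If $(\Ac,c)$ is inscribed, then so are $\Ac_X$ for $X\in L(\Ac)$ and $\Ac^H$ for $H=H_\alpha\in\Ac$. If $\alpha$ is simple for $K$ and $F\subseteq H$ is the corresponding facet, then the vertex belonging to the chamber $F$ of $\Ac^H$ is
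\[ v_F=\pi v_K=v_K-z_\alpha. \]
\end{lemma}
\begin{proof}
If $Z_X$ is the zonotope of $\Ac_X$, then some translate $t+Z_X$ is a face of $Z$. For a vertex $w$ of $Z_X$, both $t+w$ and $t-w$ are vertices of $Z$. Hence $|w|^2=|v_K|^2-|t|^2$ does not depend on $w$.

The equation $v_F=\pi v_K$ holds by the choice of the $c_Y$, and $\pi v_K=v_K-z_\alpha$ because $\alpha(v_K)=1$. Thus $|v_F|^2=|v_K|^2-c_H^2$ does not depend on $F$.
\end{proof}

\begin{lemma}\label{ranktwo}
Let $\dim V=2$ and $|\Ac|\ge2$, and suppose that points $v_K$ satisfying \eqref{H} are given.
\begin{enumerate}
\item If $\Ac(x)=\emptyset$, then every root with value $1$ at $x$ is simple for the chamber containing $x$.
\item Let $K,K'$ be the two chambers for which a root $\alpha$ is simple, and let $x\in\hat H_\alpha$. Then $\Ac(x)\ne\emptyset$ if and only if $x$ lies strictly between $v_K$ and $v_{K'}$.
\end{enumerate}
\end{lemma}
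\begin{proof}
If $\Ac(x)=\emptyset$, then $x$ lies in a chamber $K''$, and both simple roots of $K''$ are at least $1$ at $x$. Thus $x\in v_{K''}+\overline{K''}$. Conversely, for such $x$ and every $\gamma\in R_+^{K''}$ we have $\gamma(x)\ge\gamma(v_{K''})\ge1$, and $\gamma(x)=1$ only if $\gamma$ is simple. This proves (1). It also shows that the points of $\hat H_\alpha$ with empty section form the two rays $v_K+(\overline K\cap H_\alpha)$ and $v_{K'}+(\overline{K'}\cap H_\alpha)$. These have opposite directions, and they are disjoint since they lie in $K$ and $K'$.
\end{proof}

The point of the definition of $c_Y$ is that sections restrict to sections:

\begin{propo}\label{restr}
Let $(\Ac,c)$ be inscribed, $H=H_\alpha$ and $x\in\hat H_\alpha$. Then
\[ \Ac(x)^H=\Ac^H(\pi x). \]
\end{propo}
\begin{proof}
To decide whether $Y\in\Ac^H$ belongs to either side, we may replace $\Ac$ by $\Ac_Y$ and $V$ by the plane $Y^\perp$. By Lemma~\ref{closed}, the points $\pi v_K$ and $\pi v_{K'}$ are then the two points of $H$ of length $c_Y$. So Lemma~\ref{ranktwo} says that $\Ac(x)\neq\emptyset$ if and only if $|\pi x|<c_Y$.
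\end{proof}

\section{The Yang--Baxter equation}\label{ybe}

In this section $(\Ac,c)$ is inscribed. For a root $\alpha$ and a variable point $y\in V$, let $T_\alpha$ be the linear map which fixes $H_\alpha$ pointwise and multiplies $z_\alpha$ by
\[ f_\alpha(y)=\frac{\alpha(y)-1}{\alpha(y)+1}. \]
It is self-adjoint, depends rationally on $y$, and satisfies $T_{-\alpha}=T_\alpha^{-1}$. For a reflection group this is the $R$-matrix of \textsc{Yang} \cite{Y} (see \cite{Ch} for root systems), taken in the reflection representation.

Let $\alpha$ be simple for $K$, and let $K'$ be the chamber on the other side of this wall. From $v_{K'}=v_K-2z_\alpha$ and $\alpha(v_K)=1$ we obtain
\begin{equation}\label{move}
T_\alpha(y+v_K)=y+v_{K'},\qquad T_\alpha^{-1}(y-v_K)=y-v_{K'}.
\end{equation}
We attach $T_\alpha$ to the step from $K$ to $K'$. The \textsc{Yang--Baxter} equation turns out to hold even when there is no group:

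\begin{lemma}\label{flat}
The composition of the maps $T_\alpha$ along a gallery from a chamber $K$ to a chamber $K'$ only depends on $K$ and $K'$. We denote it by $T_{K',K}$.
\end{lemma}
\begin{proof}
Galleries are edge paths in $Z$, and the $2$-skeleton of $Z$ is simply connected. So it suffices to show that the composition $M$ around a two-dimensional face is the identity. All its factors fix the corresponding flat $Y$ pointwise and preserve $Y^\perp$. Passing to $\Ac_Y$, we may therefore assume $\dim V=2$.

Every line is crossed once in each direction, hence $\det M=1$. Let $v$ be the initial vertex. By \eqref{move}, $M$ fixes $y+v$, and the inverse of its adjoint fixes $y-v$. Thus $M$ preserves the line $(y-v)^\perp$. For $|y|\ne|v|$ this line does not contain $y+v$, and $\det M=1$ forces $M=\mathrm{id}$.
\end{proof}

\begin{propo}\label{count}
Let $\alpha,\beta$ be linearly independent roots, $X=H_\alpha\cap H_\beta$ and $x\in\hat H_\alpha\cap\hat H_\beta$. Assume that $x\notin\hat H_\gamma$ whenever $H_\gamma\notin\Ac_X$, and put $\Cc=\Ac(x)\setminus\Ac_X$.
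\begin{enumerate}
\item[(a)] If $\Ac(x)\cap\Ac_X\ne\emptyset$, then $|\Cc^{H_\alpha}|=|\Cc^{H_\beta}|$.
\item[(b)] If $\Ac(x)\cap\Ac_X=\emptyset$, then $|\Cc^{H_\alpha}|+|\Cc^{H_\beta}|=|\Cc|+|\Cc^X|$.
\end{enumerate}
\end{propo}
\begin{proof}
For $H\in\Cc$, each of $H\cap H_\alpha$ and $H\cap H_\beta$ determines $H\cap X$. Hence all four cardinalities are sums over $Y\in\Ac^X$ of the corresponding numbers for $\Ac_Y$. We may thus assume that $\dim V=3$, that $\Ac\ne\Ac_X$, and that $X=\RR e$ with $|e|=1$.

We write $\bar y$ for the projection of $y$ to $U=X^\perp$. Let $N$ be the set of roots $\gamma$ with $\gamma(e)>0$, let $N_\alpha$ be the analogous set for $\Ac^{H_\alpha}$, and let $\pi$ be the projection onto $H_\alpha$. Put
\[ P(y)=\prod_{\gamma\in N}f_\gamma(y),\qquad P_\alpha(y)=\prod_{\delta\in N_\alpha}f_\delta(\pi y), \]
and define $P_\beta$ in the same way.

\emph{Step 1: Counting zeros and poles.} Consider the line $\ell=\hat H_\alpha\cap\hat H_\beta$, parametrized by $y=\bar x+se$, and let $x=\bar x+s_0e$. For a nonzero rational function $g$ on $\ell$, let $\nu(g)$ be the number of poles minus the number of zeros in $(-\infty,s_0)$, counted with multiplicity. Then $\nu(gg')=\nu(g)+\nu(g')$.

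On $\ell$, each factor of $P$, $P_\alpha$, $P_\beta$ has the form $(s-b)/(s-a)$, where $(a,b)$ is the interval on which its root has absolute value less than $1$. Moving $x$ slightly along $\ell$ does not change $\Ac(x)$, so we may assume that $s_0$ is none of the endpoints. Then $\nu$ counts the intervals containing $s_0$, and Prop.~\ref{restr} gives
\[ \nu(P)=|\Cc|,\qquad\nu(P_\alpha)=|\Cc^{H_\alpha}|,\qquad\nu(P_\beta)=|\Cc^{H_\beta}|. \]

\emph{Step 2: An eigenvector.} For a chamber $D$ of $\Ac_X$, let $w_D\in U$ be its vertex, and let $D^\pm\subseteq D$ be the chamber of $\Ac$ whose closure contains $\pm e$. Put $M_D=T_{D^-,D^+}$. A shortest gallery shows that $M_D$ is the product of the $T_\gamma$, $\gamma\in N$, in some order. So $M_D$ is defined at almost all points of $\ell$, and $\det M_D=P$. We claim that if $\alpha$ is simple for $D$, then
\begin{equation}\label{eigen}
M_D\,z_\alpha=(P/P_\alpha)\,z_\alpha\qquad\text{for }y\in\hat H_\alpha .
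\end{equation}

Let $F_0,\dots,F_k$ be the chambers of $\Ac^{H_\alpha}$ in the half plane bounding $D$, ordered from $e$ to $-e$. Let $\delta_j\in N_\alpha$ be the root whose kernel $Y_j$ separates $F_{j-1}$ from $F_j$; each element of $N_\alpha$ occurs once. Let $K_j$ and $K_j'$ be the chambers of $\Ac$ with facet $F_j$ on which $\alpha$ is positive, resp.\ negative. Put $G_j=T_{K_j,K_{j-1}}$ and $G_j'=T_{K'_j,K'_{j-1}}$, so that $M_D=G_k\cdots G_1$.

Both $G_j$ and $G_j'$ are products of maps $T_\gamma$ with $Y_j\subset H_\gamma\neq H_\alpha$, and $G_j'T_\alpha=T_\alpha G_j$ by Lemma~\ref{flat}. At a generic point $y\in\hat H_\alpha$ we have $T_\alpha=\pi$, so $G_j$ preserves $\ker\pi=\RR z_\alpha$. The map induced on $V/\RR z_\alpha\cong H_\alpha$ fixes $Y_j$ pointwise. By \eqref{move} and Lemma~\ref{closed} it sends $\pi y+v_{F_{j-1}}$ to $\pi y+v_{F_j}$. Its determinant is therefore
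\[ \frac{\delta_j(\pi y+v_{F_j})}{\delta_j(\pi y+v_{F_{j-1}})}=f_{\delta_j}(\pi y). \]
Hence $M_D$ preserves $\RR z_\alpha$ and has determinant $P_\alpha$ on the quotient. This proves \eqref{eigen}. The same holds for $\beta$.

\emph{Step 3: Proof of (b).} By Lemma~\ref{ranktwo}, $\alpha$ and $\beta$ are the simple roots of a chamber $D$ of $\Ac_X$, and $\bar x=w_D$. On $\ell$, the map $M_D$ has the eigenvectors $z_\alpha,z_\beta$, which span $U$. We have $\langle v_{D^\pm},e\rangle=\pm h$ with $h=\sum_{\gamma\in N}\langle z_\gamma,e\rangle>0$. Since $M_D$ maps $y+v_{D^+}$ to $y+v_{D^-}$, it acts on $V/U$ by $g=(s-h)/(s+h)$. Taking determinants gives $P=(P/P_\alpha)(P/P_\beta)g$, that is,
\[ P_\alpha P_\beta=Pg. \]
By Lemma~\ref{closed}, $\pi x$ has distance $|\pi w_D|=c_X$ from $X$, and the vertices for $(\Ac^{H_\alpha})^X$ are $\pm he$. So Prop.~\ref{restr}, applied twice, shows that $\Cc^X\neq\emptyset$ if and only if $|s_0|<h$. Thus $\nu(g)=|\Cc^X|$, and (b) follows from Step~1.

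\emph{Step 4: Proof of (a).} Let $J$ be a rotation of $U$ by a right angle, and consider the rational function
\[ \mu(y)=\langle M_D\,J(\bar y-w_D),\ J(\bar y+w_D)\rangle \]
on $V$. It does not depend on $D$. Indeed, let $D'$ be adjacent to $D$, let $T$ be the map attached to this step, and let $f=\det T$. Then $M_{D'}=TM_DT^{-1}$ by Lemma~\ref{flat}. As $T$ is self-adjoint, $TJT=fJ$ on $U$. So \eqref{move} for $\Ac_X$ yields
\[ J(\bar y-w_{D'})=f^{-1}TJ(\bar y-w_D),\qquad J(\bar y+w_{D'})=fT^{-1}J(\bar y+w_D), \]
and substituting these leaves $\mu$ unchanged.

Now choose $D$ such that $\alpha$ is simple for it. For $y\in\ell$ we have $\alpha(\bar y-w_D)=0$, so $J(\bar y-w_D)$ is a multiple of $z_\alpha$. With $\rho$ denoting the common length of the $w_D$, equation \eqref{eigen} gives
\[ \mu=(|\bar x|^2-\rho^2)\,P/P_\alpha\qquad\text{on }\ell. \]
In the same way $\mu=(|\bar x|^2-\rho^2)P/P_\beta$ on $\ell$. By Lemma~\ref{ranktwo}, $\bar x$ lies strictly between two of the $w_D$, hence $|\bar x|<\rho$. We conclude that $P_\alpha=P_\beta$ on $\ell$, and (a) follows from Step~1.
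\end{proof}

\section{Inductive freeness of inscribed arrangements}\label{indfree}

\begin{propo}\label{zero}
Let $(\Ac,c)$ be inscribed, and let $x\in\hat H_\alpha$ lie on no other $\hat H_\gamma$. Then $\Delta(\Ac(x),H_\alpha)=0$.
\end{propo}
\begin{proof}
The other $\hat H_\gamma$ cut $\hat H_\alpha$ into regions on which the section is constant. Far out in a generic direction the section is empty, and there $\Delta=0$. So it suffices to compare two adjacent regions.

Let $x$ be a point in the relative interior of their common facet, and let $X$ be the direction of this facet. Every root with value $1$ at $x$ is constant on the facet and thus vanishes on $X$. The section on either region arises from $\Ac(x)$ by adding some of the hyperplanes $H_\beta$ with $\beta(x)=1$, $\beta\ne\alpha$. We add them one at a time.

If $\Ac(x)\cap\Ac_X\ne\emptyset$, then $\Delta(\,\cdot\,,H_\alpha)$ does not change, by the first formula of Lemma~\ref{jump} and Prop.~\ref{count}(a). Otherwise there is only one such $\beta$, by Lemma~\ref{ranktwo}(1), and we use the second formula and Prop.~\ref{count}(b). So on both regions $\Delta$ has the value $\Delta(\Ac(x),H_\alpha)$.
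\end{proof}

We call $x\in V$ \emph{generic} if the numbers $\operatorname{dist}(x,H)/c_H$, $H\in\Ac$, are nonzero and pairwise different.

\begin{theor}\label{main}
Let $(\Ac,c)$ be inscribed.
\begin{enumerate}
\item Let $x$ be generic, sort $\Ac=\{H_1,\dots,H_n\}$ by increasing $\operatorname{dist}(x,H)/c_H$, and put $\Ac_i=\{H_1,\dots,H_i\}$. Then $(\Ac_0,\dots,\Ac_n)$ is an inductive chain.
\item The section $\Ac(x)$ is inductively free for every $x\in V$.
\end{enumerate}
\end{theor}
\begin{proof}
First, (1) implies (2). For small $\varepsilon>0$, all points near $(1+\varepsilon)x$ have the section $\Ac(x)$, and the section at a generic point is a member of its chain.

We prove (1) by induction on $\dim V$, the case $\dim V\le1$ being trivial. Let $\alpha_i$ be the root of $H_i$ which is positive at $x$, so that $\alpha_i(x)=\operatorname{dist}(x,H_i)/c_{H_i}$. The point $x_i=x/\alpha_i(x)$ lies on $\hat H_{\alpha_i}$ and on no other $\hat H_\gamma$, and $\Ac(x_i)=\Ac_{i-1}$. By Prop.~\ref{restr}, $\Ac_{i-1}^{H_i}$ is a section of the inscribed arrangement $\Ac^{H_i}$, so it is inductively free by induction. By Prop.~\ref{zero} and Thm.~\ref{abe}, $\Ac_i$ is free. As this holds for all $i$, Thm.~\ref{terao} gives $\exp\Ac_{i-1}^{H_i}\subseteq\exp\Ac_{i-1}$.
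\end{proof}

\begin{corol}\label{hered}
Inscribed arrangements are hereditarily inductively free. Moreover, Thm.~\ref{main} applies to each of their restrictions.
\end{corol}
\begin{proof}
Use Lemma~\ref{closed} repeatedly, and note that $\Ac=\Ac(0)$.
\end{proof}

\begin{corol}
The mirrors of a finite real reflection group which meet a given ball form an inductively free arrangement.
\end{corol}
\begin{proof}
Take all widths equal to the radius, or slightly larger if the ball is closed.
\end{proof}

\begin{remar}
The exponents can be read off from the chain. By Thm.~\ref{terao}, for $k\ge1$ the number of exponents of $\Ac_j$ which are at least $k$ equals the number of $i\le j$ with $i-|\Ac_i^{H_i}|=k$. These numbers take the place of the heights in the dual partition formula of \cite{ABCHT}.
\end{remar}

\begin{remar}
The lexicographic ordering of the positive roots of a \textsc{Weyl} group is the ordering by their values at a suitable dominant point. For \textsc{Weyl} arrangements, Thm.~\ref{main} thus explains the success of the lexicographic heuristic in \cite{BC}.
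\end{remar}

\section{Ideals of finite root systems}\label{ide}

Let $\Phi\subset V$ be a finite reduced root system, not necessarily crystallographic. The lengths of the roots in the different orbits of its reflection group are arbitrary. We fix positive roots $\Phi_+$ and write $\beta\le\gamma$ if $\gamma-\beta$ is a nonnegative real combination of simple roots. An \emph{ideal} is a downward closed subset $I\subseteq\Phi_+$, and $\Ac_I=\{\beta^\perp\mid\beta\in I\}$.

With the widths $1/|\beta|$, the reflection arrangement is inscribed, and its roots in the sense of Section~\ref{insc} are the forms $\langle\beta,\cdot\rangle$. We call $I$ \emph{linear} if
\[ I=\{\beta\in\Phi_+\mid\langle\beta,x\rangle<1\} \]
for some $x$ in the dominant chamber. In this case $\Ac_I$ is a section, so it is inductively free by Thm.~\ref{main}. Every ideal is linear if $\Phi$ is crystallographic (\textsc{Shi} \cite{S}) or of type $H_3$ (\textsc{Chen} and \textsc{Kriloff} \cite{CK}).

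\subsection{All types except $F_4$ and $H_4$}

\begin{propo}\label{easy}
If $\Phi$ has no component of type $F_4$ or $H_4$, then $\Ac_I$ is inductively free for every ideal $I$.
\end{propo}
\begin{proof}
We may assume that $\Phi$ is irreducible of rank $r\ge3$. By the above, only
\[ \Phi_+=\{e_i\pm e_j\mid 1\le i<j\le r\}\cup\{\kappa e_i\mid 1\le i\le r\},\qquad\kappa>0, \]
remains. Here $\beta\le\gamma$ means that all partial sums of the coordinates of $\gamma-\beta$ are nonnegative.

Let $\kappa\le2$, and take two roots in $I$ whose first nonzero coordinate is the $i$-th. Their span contains a positive root in $\langle e_{i+1},\dots,e_r\rangle$. This root lies below one of the two, because for $j,k>i$ we have
\begin{gather*}
e_j\pm e_k\le e_i\pm e_k,\qquad e_j-e_k\le e_i+e_j,\\
\kappa e_j\le e_i+e_j,\qquad\kappa e_j\le\kappa e_i.
\end{gather*}
So it belongs to $I$. Hence $\Ac_I$ is supersolvable \cite[Thm.~4.3]{BEZ} and therefore inductively free \cite[Thm.~4.2]{JT}.

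For $\kappa>2$ we show that $I$ is linear. There is a $k$ such that $\kappa e_i\in I$ if and only if $i\ge k$. In the root system of type $C_r$, consider the ideal generated by the roots $e_i\pm e_j$ of $I$ and the $2e_i$ with $i\ge k$. Since $2e_i\le\kappa e_i$, it contains the same roots $e_i\pm e_j$ as $I$. It is linear, given by a point with coordinates $x_1>\dots>x_r>0$, and $x_i<1/2$ for $i\ge k$.

Choose an increasing bijection $\varphi$ of $\RR$ with $\varphi(-t)=-\varphi(t)$ and $\varphi(t+1)=\varphi(t)+1$, such that $\varphi(x_i)<1/\kappa$ if and only if $i\ge k$. This is possible because $1/\kappa<1/2$ and $\varphi$ may be any increasing bijection on $[0,1/2]$. The conditions $x_i\pm x_j<1$ and $\varphi(x_i)\pm\varphi(x_j)<1$ are equivalent. Thus $(\varphi(x_1),\dots,\varphi(x_r))$ defines $I$.
\end{proof}

\subsection{The root systems of type $F_4$ and $H_4$}

We first pass from linear ideals to arbitrary ones at the level of freeness.

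\begin{propo}\label{free}
For every $\Phi$ and every ideal $I$, the arrangement $\Ac_I$ is free.
\end{propo}
\begin{proof}
Sort $\Phi_+=\{\beta_1,\dots,\beta_n\}$ by the values at a generic dominant point. The sets $I_k=\{\beta_1,\dots,\beta_k\}$ are linear ideals, so their arrangements are free. We prove the claim for all $I\subseteq I_k$ by induction on $k$, and for fixed $k$ by descending induction on $|I|$. We may assume that $\beta_k\in I\ne I_k$. Choose $\beta$ minimal in $I_k\setminus I$, and put
\[ H=\beta_k^\perp,\qquad H'=\beta^\perp,\qquad\Bc=\Ac_I\setminus\{H\},\qquad\Bc'=\Bc\cup\{H'\}. \]
By induction $\Bc$, $\Bc'$ and $\Bc'\cup\{H\}$ are free.

Suppose first that $\Bc^H=(\Bc')^H$. This arrangement is free by Thm.~\ref{terao}. For a flat $Y\subset H$ of codimension three, $\Bc_Y$ and $\Bc_Y\cup\{H\}$ belong to ideals of the root system $\Phi\cap Y^\perp$ of rank three, so they are free by Prop.~\ref{easy}. Hence $\Delta(\Bc,H)=0$ by Thm.~\ref{terao} and Lemma~\ref{local}, and $\Ac_I$ is free by Thm.~\ref{abe}.

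Otherwise $d:=|\Bc|-|\Bc^H|=|\Bc'|-|(\Bc')^H|$. Let $\alpha$ be a linear form defining $H$. By Thm.~\ref{terao} for $\Bc'$, there is a $\theta\in D(\Bc')\subseteq D(\Bc)$ of degree $d$ with $\theta(\alpha)\notin(\alpha)$. By \cite[Prop.~4.41]{OT}, there is a homogeneous polynomial $b$ of degree $d$ such that $\eta(\alpha)\in(\alpha,b)$ for all $\eta\in D(\Bc)$.

Let $\eta_1,\dots,\eta_r$ be a homogeneous basis of $D(\Bc)$, and write $\eta_i(\alpha)\equiv g_ib$ modulo $\alpha$ with homogeneous $g_i$. Since $\theta(\alpha)$ is a nonzero constant multiple of $b$ modulo $\alpha$, some $g_i$ is a nonzero constant, say $g_1=1$. Then $\alpha\eta_1$ and the $\eta_i-g_i\eta_1$, $i>1$, lie in $D(\Ac_I)$. They form a basis by \textsc{Saito}'s criterion \cite[Thm.~4.19]{OT}.
\end{proof}

\begin{lemma}\label{h4}
Let $\Phi$ be of type $H_4$ with simple roots $\alpha_1,\dots,\alpha_4$. Let $\alpha=\sum a_i\alpha_i$ and $\beta=\sum b_i\alpha_i$ be positive roots. If $\langle\alpha,\alpha_k\rangle>0$ and $b_i\le a_i$ for all $i\ne k$, then $b_k\le a_k$.
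\end{lemma}
\begin{proof}
Scale the roots to have squared length $2$. Let $\tau=(1+\sqrt5)/2$, and denote the conjugation of $\ZZ[\tau]$ by a prime. The \textsc{Gram} matrix $G$ of the simple roots is tridiagonal, with diagonal entries $2$ and off-diagonal entries $-1,-1,-\tau$. The matrix $G'$ is positive definite, and the largest diagonal entry of its inverse is
\[ \frac{8-2(\tau')^2}{8-3(\tau')^2}<\frac98. \]
The conjugate coefficient vector of a root has squared length $2$ with respect to $G'$. By the \textsc{Cauchy--Schwarz} inequality, every coefficient $a\in\ZZ[\tau]$ of a root therefore satisfies $|a'|<3/2$.

Nonzero elements of $\ZZ[\tau]$ have a nonzero integer as norm. So two different coefficients differ by more than $1/3$. Further, there is no coefficient with $0<a<1$, since it would be a unit $\tau^{-m}$ with $m\ge1$, and $|a'|\ge\tau>3/2$.

Now assume $b_k>a_k$. From $\langle\alpha,\alpha_k\rangle>0$ we get $a_k>0$, so $b_k>a_k\ge1$ and $\beta\neq\alpha_k$. We have
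\[ \langle\beta,\alpha_k\rangle-\langle\alpha,\alpha_k\rangle=2(b_k-a_k)+\sum_{i\ne k}|G_{ik}|(a_i-b_i)>\tfrac23. \]
Both products on the left lie in $\{\tau-1,1,\tau\}$, so their difference is $1$. The sum over $i\neq k$ is then less than $1/3$, hence zero. This leaves $b_k-a_k=1/2\notin\ZZ[\tau]$, a contradiction.
\end{proof}

\begin{propo}\label{rankfour}
Let $\Phi$ be of type $F_4$ or $H_4$, and let $\alpha$ be a maximal element of an ideal $I$. Then $\Ac_I^{\alpha^\perp}$ is inductively free.
\end{propo}
\begin{proof}
All these restrictions are free, by Prop.~\ref{free} and Thm.~\ref{terao}.

In type $F_4$, the restriction of the whole arrangement to $\alpha^\perp$ is defined over $\mathbb Q$ and has $13$ planes. It is inductively free by Cor.~\ref{hered}. By \cite{ACKN}, a free arrangement of at most $12$ planes in $\mathbb C^3$ is inductively free unless it has the lattice of the dual \textsc{Hesse} arrangement, of the pentagonal arrangement with $11$ planes, or of the reflection arrangement of $G(4,4,3)$. None of these is realizable over $\mathbb Q$.

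In type $H_4$ we use induction on $|I|$. If $I$ has a second maximal element $\beta$, then $\Ac_I^{\alpha^\perp}$ arises from the inductively free arrangement $\Ac_{I\setminus\{\beta\}}^{\alpha^\perp}$ by adding at most one plane. As $\dim\alpha^\perp=3$, it is inductively free by Thm.~\ref{terao}.

So let $I=\{\beta\in\Phi_+\mid\beta\le\alpha\}$. If $\alpha$ is simple, the restriction is empty. Otherwise choose $k$ with $\langle\alpha,\alpha_k\rangle>0$, and let $\sigma$ be the reflection along $\alpha_k$. By Lemma~\ref{h4}, $I$ consists of the positive roots with $b_i\le a_i$ for all $i\ne k$. Hence $\alpha_k\in I$, and $\Ac_I$ is invariant under $\sigma$.

An element of $I$ above $\sigma\alpha$ lies on the line $\alpha+\RR\alpha_k$, so it is $\alpha$ or $\sigma\alpha$. Thus $\sigma\alpha$ is maximal in the ideal $I\setminus\{\alpha\}$. Since $\alpha^\perp$ and $\alpha_k^\perp$ have the same intersection with $(\sigma\alpha)^\perp$, we get
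\[ \Ac_I^{\alpha^\perp}\cong\Ac_I^{(\sigma\alpha)^\perp}=\Ac_{I\setminus\{\alpha\}}^{(\sigma\alpha)^\perp}, \]
and the last arrangement is inductively free by induction.
\end{proof}

\subsection{Summary}

\begin{theor}\label{ideals}
For every ideal $I$ of every finite root system, $\Ac_I$ is inductively free.
\end{theor}
\begin{proof}
We may assume that $\Phi$ is irreducible, and by Prop.~\ref{easy} that it is of type $F_4$ or $H_4$. Remove a maximal element from $I$ and use induction, together with Prop.~\ref{free}, Prop.~\ref{rankfour} and Thm.~\ref{terao}.
\end{proof}

\section{A crystallographic arrangement with twelve planes}\label{counter}

One might hope that Thm.~\ref{main} holds for all crystallographic arrangements, given suitable widths. For a simplicial arrangement with arbitrary widths, let $v_K$ now denote the point at which all simple roots of $K$ take the value $1$. Then \eqref{H} says that the other positive roots have height greater than $1$. This holds for inscribed arrangements, and also for the integral roots of any crystallographic arrangement. We show that the hope fails for widths satisfying \eqref{H}; we do not know what happens for other widths.

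\begin{propo}\label{necess}
Let $\Ac$ be a simplicial arrangement in $\RR^3$ with widths satisfying \eqref{H}, and suppose that all sections are free. Then for each root $\alpha$ there is a vector $u_\alpha\ne0$ such that $v_K-v_{K'}=u_\alpha$ whenever $\alpha$ is simple for $K$ and $K'$ is the chamber on the other side of this wall.
\end{propo}
\begin{proof}
Fix a line $X=\RR e$ in $L(\Ac)$. We use the notation $D$, $D^\pm$ and $\Cc$ of Section~\ref{ybe}. The simple roots of $D$ are simple for $D^\pm$, so $\Ac_X$ inherits \eqref{H}, and Lemma~\ref{ranktwo} applies to it. The conclusion of Prop.~\ref{zero} holds by Thm.~\ref{terao}. We first deduce that of Prop.~\ref{count}.

Part (b) is immediate from Lemma~\ref{jump}. In case (a), the roots $\alpha_1,\dots,\alpha_k$ with value $1$ at $x$ lie on an affine line. We number them in their order on this line and put $n_i=|\Cc^{H_{\alpha_i}}|$. If $x$ moves off $x+X$ within $\hat H_{\alpha_i}$, then the section gains the $H_{\alpha_j}$ with $j<i$ on one side and those with $j>i$ on the other. So Lemma~\ref{jump} gives
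\[ \sum_{j<i}(n_j-n_i)=\sum_{j>i}(n_j-n_i)\qquad(1\le i\le k). \]
Subtracting consecutive equations yields $(2i-k)(n_i-n_{i+1})=0$. Together with the equation for $i=1$, this shows that all $n_i$ are equal.

Now we integrate along lines $x+se$, $s\in\RR$. The integral $L_0$ of $|\Cc|$ is the same for all these lines. The integral $L_\alpha$ of $|\Cc^{H_\alpha}|$ is the same for all such lines in $\hat H_\alpha$, because the condition $Y\in\Cc^{H_\alpha}$ is invariant under translation by $Y$. By symmetry $L_{-\alpha}=L_\alpha$.

Let $\alpha,\beta$ be the simple roots of $D$. As in the proof of Lemma~\ref{ranktwo}, the points of $\hat H_\alpha\cap\hat H_\beta$ with nonempty section are those strictly between $v_{D^-}$ and $v_{D^+}$. So (b) gives
\[ v_{D^+}-v_{D^-}=(L_\alpha+L_\beta-L_0)\,e. \]
This vector does not depend on $D$. If $|\Ac_X|=2$, this is clear. Otherwise any two planes of $\Ac_X$ have roots which are not the simple roots of a chamber, and (a) shows that all $L_\alpha$ are equal.

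For adjacent $D,D'$, and using $v_{-K}=-v_K$, we obtain
\[ v_{D^+}-v_{(D')^+}=v_{D^-}-v_{(D')^-}=v_{(-D')^+}-v_{(-D)^+}. \]
Thus $v_K-v_{K'}$ is the same for two facets in $H_\alpha$ which meet in the ray through $e$. Since this ray was arbitrary, the claim follows.
\end{proof}

\begin{theor}
The twelve planes in $\RR^3$ defined by
\[ x_i,\quad p_i=x_j+x_k,\quad m_i=x_j-x_k,\quad t_i=x_j+x_k-x_i, \]
where $(i,j,k)$ runs through the cyclic permutations of $(1,2,3)$, form a crystallographic arrangement. For every choice of widths satisfying \eqref{H}, it has a section which is not free.
\end{theor}
\begin{proof}
The localizations of rank two are
\begin{align*}
&\{x_j,x_k,p_i,m_i\},\ \{x_i,m_i,t_j,t_k\}&&\text{(six quadruples)},\\
&\{m_1,m_2,m_3\},\ \{m_i,p_j,p_k\},\ \{x_i,p_i,t_i\}&&\text{(seven triples)},\\
&\{t_i,m_i\},\ \{t_i,p_j\},\ \{t_i,p_k\}&&\text{(nine pairs)}.
\end{align*}
So the sphere is cut into $84$ regions by $126$ edges, and all regions are triangles. In each localization the given forms and their negatives are a crystallographic root system of type $B_2$, $A_2$ or $A_1\times A_1$. Hence the forms of the walls of adjacent chambers generate the same lattice, and the arrangement is crystallographic.

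Assume that \eqref{H} holds and that all sections are free. Let $K,K''$ be two chambers with simple root $\alpha$ whose facets in $H_\alpha$ are adjacent along a line $X$. Then $\alpha(v_K-v_{K''})=0$. By Prop.~\ref{necess}, $\alpha$ therefore vanishes on a signed sum of the vectors $u_\beta$, one for each plane $H_\beta\in\Ac_X\setminus\{H_\alpha\}$. We index these vectors by the given forms.

The pairs show that $p_2$ and $p_3$ vanish on $u_{t_1}$, so $u_{t_1}$ is a nonzero multiple of $(-1,1,1)$. They also show that $t_2$ and $t_3$ vanish on $u_{p_1}$, and so does $x_1=(t_2+t_3)/2$. But the triple $\{x_1,p_1,t_1\}$ shows that $x_1$ vanishes on $u_{t_1}\pm u_{p_1}$ for one of the signs, a contradiction.
\end{proof}

\end{document}
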